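\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}

\title{Metric Currents in Euclidean Space\\ Which Are Not Flat Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper disproves the flat chain conjecture of Ambrosio and Kirchheim for $k$-currents in $\R^n$ whenever $2\le k\le n-1$, that is, in all cases except those in which it is known to hold. For every $k\ge2$ we construct a compact set in $\R^{k+1}$ which supports a non-zero metric $k$-current of finite mass, but no non-zero flat chain of any dimension $m\ge 2$. The set can be made null for any Hausdorff gauge smaller than $t^k$, and this is optimal. The proof tests the current under a sequence of local models, and exploits that bounded closed forms can be aggregated along these models whereas Jacobians cannot. \\
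{\bf Keywords:} metric currents, flat chain conjecture, weak continuity of Jacobians, localization, aggregation, pure unrectifiability \\
{\bf MSC2020:} 49Q15, 28A75, 26B05, 46A20
\end{abstract}

\section{Introduction}

The theory of metric currents developed in \cite{AK} replaces smooth differential forms by tuples of Lipschitz functions. In $\R^n$, every flat chain of finite mass in the sense of \cite{F} defines a metric current, and every compactly supported metric current $T$ defines a classical current $\tilde T$ of finite mass, see \cite[Theorem 11.1]{AK}. The \emph{flat chain conjecture}, posed in \cite[Section 11]{AK}, asserts that $\tilde T$ is always a flat chain.

For $k$-currents in $\R^n$, the conjecture was proved in \cite{S} for $k=1$ and in \cite{DR} for $k=n$. To the best of our knowledge, the cases $2\le k\le n-1$ have remained open. We show that it fails in all of them, see Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. The failure is of a strong kind: our $k$-current lives on a set which supports no non-zero flat chain of dimension two or more.

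Our argument resembles a principle which \cite{LS} formulate for sets of random variables under a non-dominated family of probability measures. A theorem valid under one dominating measure is applied under each member of the family, and the conclusions are then \emph{lifted}. Whether a set is determined by such local tests depends on its stability under \emph{aggregation}, that is, under the pasting of local objects. Disjoint supports are what makes pasting possible, see \cite[Sections 3.2 and 5.2]{LS}. Here, a similar kind of pasting distinguishes the two classes of test objects which the conjecture compares. Metric currents are tested by Jacobians $d\pi_1\wedge\dots\wedge d\pi_k$ of Lipschitz maps, while flat chains are tested by all bounded forms with bounded differential.

Our local models are finite unions of thin slabs. They are nested and converge to a singular measure. In the $j$-th step, the slabs are tilted by an angle $\eta_j$ in a non-integrable way, and this tilt is detected by a single Jacobian. Apart from a constant of size $\eta_j$, these Jacobians live on disjoint layers. They can therefore be aggregated into one bounded closed form, which detects $\sum_j\eta_j$. One Lipschitz map cannot do the same. Its averaged tangential derivatives almost form a bounded martingale, so its Jacobian detects only $(\sum_j\eta_j^2)^{1/2}$, up to summable errors. It remains to choose $(\eta_j)$ in $\ell^2\setminus\ell^1$.

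The closest earlier result is due to \cite{T}, where the version of the conjecture for the local currents of \cite{L} is disproved. Those currents need not have finite mass, and the examples do not decide the conjecture of \cite{AK}. Another proof for $k=1$ is given in \cite{MM}, and \cite{DM} propose a Lusin type theorem for forms which would imply the full conjecture. Purely $2$-unrectifiable normal currents are constructed in \cite{S2}, in non-Euclidean spaces. An unpublished example of A.~M\'ath\'e is reported to give a measure in $\R^3$ which has two independent decompositions into curves and is carried by a purely $2$-unrectifiable set. We have not seen this example, and our set may resemble it. The decisive additional point here is the weak continuity of Jacobians. Two further ideas have precedents. That tangential derivatives cannot oscillate on many scales, and that this restricts Jacobians, goes back to \cite{BK,Mc} and is also used in \cite{T}. Summing test functions over nested open sets is a device from the study of non-differentiability sets, see \cite{ACP} and \cite[Section 2]{MP}.

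Section~\ref{sec:prelim} fixes the notation, and Section~\ref{sec:tests} contains the lifting and aggregation lemmas. The local models are built in Section~\ref{sec:models}. We test them with Jacobians in Section~\ref{sec:jac} and with closed forms in Section~\ref{sec:forms}. The main result follows in Section~\ref{sec:main}, and Section~\ref{sec:appl} gives applications.

\section{Preliminaries and Notation}\label{sec:prelim}

\subsection{Basics}

We fix $k\ge2$ and write points of $\R^{k+1}$ as $(x,z)\in\R^k\times\R$. The letter $C$, and the constant in $O(\cdot)$, denote numbers which depend only on $k$ and may change from line to line. Vectors, matrices and forms carry Euclidean norms, and $\|\cdot\|$ is the supremum norm. We write $|A|$ for Lebesgue measure and $\avg_A$ for the Lebesgue average over $A$. Cubes are closed and parallel to the axes.

For a smooth map $\pi\colon\R^{k+1}\to\R^k$ and $p\in\R^k$ let
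\[
D^p\pi:=D_x\pi+\partial_z\pi\otimes p .
\]
If $g$ is affine with gradient $p$, this is the derivative of $x\mapsto\pi(x,g(x))$.

\begin{lem}\label{lem:stokes}
Let $Q\subseteq\R^k$ be a cube of side $\rho$, and let $\varphi,\psi\colon Q\to\R^k$ be smooth and $3$-Lipschitz. Then
\[
|\avg_Q(D\varphi-D\psi)|+|\avg_Q(\det D\varphi-\det D\psi)|\le C\|\varphi-\psi\|/\rho .
\]
\end{lem}
\begin{proof}
The first term is estimated by the divergence theorem. The difference of the determinants is the sum over $i$ of the forms
\[
d\varphi_1\wedge\dots\wedge d\varphi_{i-1}\wedge d(\varphi_i-\psi_i)\wedge d\psi_{i+1}\wedge\dots\wedge d\psi_k .
\]
Each of them has a primitive bounded by $C\|\varphi-\psi\|$, and Stokes' theorem applies.
\end{proof}

\subsection{Metric Currents and Flat Chains}

\begin{defi}[{\cite[Section 3]{AK}}]\label{def:metric}
A metric $k$-current in $\R^n$ is a multilinear functional $T(f,\pi)=T(f,\pi_1,\dots,\pi_k)$ of a bounded Lipschitz function $f$ and Lipschitz functions $\pi_1,\dots,\pi_k$ with the following properties.
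\begin{enumerate}[nosep]
\item (Continuity) $T(f,\pi^\nu)\to T(f,\pi)$ whenever $\pi^\nu\to\pi$ pointwise with uniformly bounded Lipschitz constants.
\item (Locality) $T(f,\pi)=0$ if some $\pi_i$ is constant on a neighborhood of $\{f\ne0\}$.
\item (Finite mass) There is a finite Borel measure $\mu$, which we call a control measure, such that $|T(f,\pi)|\le\prod_i\Lip(\pi_i)\int|f|\,d\mu$.
\end{enumerate}
\end{defi}

We say that $T$ is supported in a closed set if some control measure is. The classical current $\tilde T$ is obtained by letting the $\pi_i$ be coordinate functions:
\[
\tilde T(f\,dy_{i_1}\wedge\dots\wedge dy_{i_k}):=T(f,y_{i_1},\dots,y_{i_k}).
\]

Of the definition of a flat $m$-chain $F$ in \cite[4.1.12]{F} we need the following. It has compact support, and for each $\varepsilon>0$ there is a compactly supported current $N$ such that $N$ and $\partial N$ have finite mass and
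\begin{equation}\label{eq:flat}
|(F-N)(\omega)|\le\varepsilon\max\{\|\omega\|,\|d\omega\|\}
\end{equation}
for all smooth $m$-forms $\omega$. The mass of $F$ itself may be infinite.

\begin{lem}\label{lem:flat}
Let $F$ be a flat $m$-chain. Let $\beta_\nu$ be smooth forms of a fixed degree $d<m$ with $\|\beta_\nu\|\to0$ and $\sup_\nu\|d\beta_\nu\|<\infty$. Then $F(d\beta_\nu\wedge\gamma)\to0$ for every smooth compactly supported form $\gamma$ of degree $m-d-1$.
\end{lem}
\begin{proof}
The forms $\omega_\nu:=d\beta_\nu\wedge\gamma$ and $d\omega_\nu=\pm d\beta_\nu\wedge d\gamma$ are uniformly bounded. By \eqref{eq:flat} it therefore suffices to observe that
\[
N(\omega_\nu)=\partial N(\beta_\nu\wedge\gamma)\pm N(\beta_\nu\wedge d\gamma)\to0 .\qedhere
\]
\end{proof}

\section{Lifting and Aggregation}\label{sec:tests}

\subsection{Lifting Weak Continuity}

Let $\cJ$ be the set of pairs $(f,\pi)$, where $f\colon\R^{k+1}\to\R$ and $\pi\colon\R^{k+1}\to\R^k$ satisfy $\|f\|\le1$, $\Lip(f)\le1$ and $\Lip(\pi)\le1$. Under Lebesgue measure, the continuity axiom is the classical weak$^*$ continuity of Jacobians. The next lemma lifts it to a limit which may be singular.

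\begin{lem}\label{lem:lift}
Let $T_j$ be metric $k$-currents in $\R^{k+1}$ whose control measures $\mu_j$ converge weakly to a finite measure $\mu$. Suppose that
\begin{equation}\label{eq:cauchy}
\lim_{N\to\infty}\ \sup_{j,j'\ge N}\ \sup_{(f,\pi)\in\cJ,\ \pi\text{ smooth}}|T_j(f,\pi)-T_{j'}(f,\pi)|=0 .
\end{equation}
Then $T:=\lim_jT_j$ exists and is a metric current with control measure $\mu$.
\end{lem}
\begin{proof}
Mollifying $\pi$ and using the continuity of $T_j$ and $T_{j'}$, we may drop smoothness from \eqref{eq:cauchy}. By multilinearity, $T_j(f,\pi)$ then converges for every $f$, uniformly over all $\pi$ with a given bound on $\Lip(\pi)$. Hence $T$ inherits continuity. Multilinearity, locality and the mass bound pass to pointwise limits.
\end{proof}

\subsection{Aggregation of Closed Forms}

The following notion for differential forms resembles the coherent families of \cite{LS}. A closed form cannot be cut off freely, so we allow a constant remainder.

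\begin{defi}\label{def:coherent}
Let $\theta$ be a constant $2$-form. Smooth $1$-forms $\alpha_1,\dots,\alpha_N$ are \emph{$\theta$-coherent} with residues $\eta_1,\dots,\eta_N\ge0$ if there are open sets $U_1\supseteq\dots\supseteq U_{N+1}$ such that
\[
\spt\alpha_j\subseteq U_j\qquad\text{and}\qquad d\alpha_j=\eta_j\theta\ \text{ on }U_{j+1}.
\]
Their \emph{aggregator} is $\alpha:=\sum_j\alpha_j$.
\end{defi}

\begin{lem}\label{lem:aggr}
The aggregator satisfies $d\alpha=(\sum_j\eta_j)\theta$ on $U_{N+1}$, and
\[
\|d\alpha\|\le\max_j\|d\alpha_j\|+|\theta|\sum_j\eta_j .
\]
\end{lem}
\begin{proof}
The first claim is clear. The layers $U_j\setminus U_{j+1}$ are disjoint, and outside its own layer $d\alpha_j$ equals $0$ or $\eta_j\theta$. This gives the second claim.
\end{proof}

\section{A Sequence of Local Models}\label{sec:models}

A \emph{slab} is a set
\[
B=\{(x,z)\colon x\in Q,\ |z-g(x)|\le\delta\},
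\]
where $Q\subseteq\R^k$ is a cube of side $\ell\ge\delta>0$ and $g$ is affine. Its \emph{slope} is $p_B:=\nabla g$, and its \emph{leaves} are the graphs of $g+t$ over $Q$, $|t|\le\delta$. We call $B$ \emph{admissible} if $|p_B|\le1$. For $c\in\{1,2\}$ we also use the open enlargements
\[
B^{(c)}:=\{(x,z)\colon \dist_\infty(x,Q)<c\delta,\ |z-g(x)|<(1+c)\delta\}.
\]

\subsection{The Construction}

For $j\ge0$ set
\[
\eta_j:=\frac1{j+3},\qquad M_j:=2^{j+3},
\]
and let $(i_j,l_j)$ run periodically through the pairs $1\le i<l\le k$. Then $\sum_j\eta_j^2\le1/2$, while $\sum\{\eta_j\colon(i_j,l_j)=(i,l)\}=\infty$ for every pair.

Generation $0$ consists of the slab $[0,1]^k\times[-1,1]$. All slabs of generation $j$ will have the same parameters $\ell_j$ and $\delta_j$. To pass to generation $j+1$ we drop the index $j$. Choose $r\le\delta/M$ such that $\ell/r$ is an even integer, and set
\begin{equation}\label{eq:scales}
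\lambda:=r/M,\qquad a:=r/M^2,\qquad s:=r/M^3 .
\end{equation}
Let $\ell_{j+1}:=a-2s$, and choose any $\delta_{j+1}\in(0,s/8]$. Note that $r_j\le\ell_j\le8^{-j}$.

Let $B$ be an admissible slab of generation $j$, with base $Q$ and function $g$. Cut $Q$ into strips of width $r$ perpendicular to $e_i$, and let $\sigma=\sigma(x_i)$ take the values $+1$ and $-1$ alternately on these strips. Next, cut $Q$ into cubes $q$ of side $a$. Each $q$ lies in one strip and so has a sign $\sigma(q)$. Let $c(q)$ be the center of $q$, and let $q^-$ be the concentric cube of side $a-2s$. For every $q$ and every integer $m$ with $|m|s\le\delta-2a$ define
\begin{align*}
g_{q,m}(x)&:=g(x)+\sigma(q)\,\eta\,(x_l-c_l(q))+ms,\\
Z_{q,m}&:=\{(x,z)\colon x\in q,\ |z-g_{q,m}(x)|\le s/2\},\\
B_{q,m}&:=\{(x,z)\colon x\in q^-,\ |z-g_{q,m}(x)|\le\delta_{j+1}\}.
\end{align*}
We call the $Z_{q,m}$ the \emph{cells} and the $B_{q,m}$ the \emph{children} of $B$. Generation $j+1$ consists of the children of all admissible slabs of generation $j$. The following facts are read off from the definitions.
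\begin{enumerate}[nosep,label=(G\arabic*)]
\item The cells lie in $B$, have disjoint interiors and equal volumes, and have diameter at most $Ca$. They cover $\{(x,z)\in B\colon|z-g(x)|\le\delta-4a\}$, hence all of $B$ up to a fraction $O(1/M)$.
\item The enlargement $B_{q,m}^{(2)}$ lies in the interior of $Z_{q,m}$. By induction, the sets $B^{(2)}$ of one generation are pairwise disjoint.
\item Half of the children have slope $p_B+\eta e_l$, and half have slope $p_B-\eta e_l$.
\end{enumerate}

Let $K_j$ be the union of the admissible slabs of generation $j$, and set
\[
K:=\bigcap_{j\ge0}K_j .
\]
This is a compact and totally disconnected set.

\subsection{The Associated Measures and Currents}

We choose a random sequence of slabs $(B_j)$, starting with the slab of generation $0$. If $B_j$ is admissible, then $B_{j+1}$ is chosen uniformly among its children. Otherwise $B_{j+1}:=B_j$. Let $A_j$ be the event that $B_j$ is admissible. These events decrease to some event $A$.

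By (G3), the slopes $p_{B_j}$ form a martingale which starts at $0$ and has increments bounded by $\eta_j$. Thus $\PP(A_j^c)\le\E|p_{B_j}|^2\le1/2$, and
\begin{equation}\label{eq:survive}
\PP(A)\ge1/2 .
\end{equation}

For a slab $B$ and $|t|\le\delta$ put $\gamma_t(x):=(x,g(x)+t)$, and let
\[
T_B(f,\pi):=\frac1{2\delta}\int_{-\delta}^{\delta}\avg_Q\big[(f\circ\gamma_t)\det D(\pi\circ\gamma_t)\big]\,dt .
\]
This is a metric current. Indeed, continuity follows from the weak$^*$ continuity of Jacobians on each leaf, see \cite[Example 3.2]{AK}, and dominated convergence. For smooth $\pi$ we have $T_B(f,\pi)=\avg_B(f\det D^{p_B}\pi)$. Our \emph{local models} are the measures and currents
\[
\mu_j(f):=\E[\mathbf 1_{A_j}\avg_{B_j}f],\qquad T_j:=\E[\mathbf 1_{A_j}T_{B_j}].
\]
Both expectations are finite sums, and $C\mu_j$ is a control measure for $T_j$. On $A$, the slabs $B_j$ shrink to a point of $K$. Hence $\mu_j$ converges weakly to a finite measure $\mu$ on $K$. Moreover,
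\begin{equation}\label{eq:nonzero}
T_j(1,x_1,\dots,x_k)=\PP(A_j).
\end{equation}

\section{Jacobians under the Local Models}\label{sec:jac}

Throughout this section $\pi\colon\R^{k+1}\to\R^k$ is smooth and $1$-Lipschitz. For a slab $B$ set
\[
G(B):=\avg_BD^{p_B}\pi,\qquad J(B):=\avg_B\det D^{p_B}\pi .
\]
All slabs which occur have slope at most $2$ in norm, so $|G(B)|+|J(B)|\le C$.

\subsection{The Local Estimate}

One step of the construction changes $D^p\pi$ by $O(\eta)$. The point of the next result is that the mean Jacobian changes by much less, unless $G$ oscillates.

\begin{prop}\label{prop:local}
Let $B$ be an admissible slab of generation $j$, and let $B'$ be a uniformly chosen child of $B$. Then, with $\eta=\eta_j$ and $M=M_j$,
\begin{align}
|\E G(B')-G(B)|&\le C/M,\label{eq:G}\\
|\E J(B')-J(B)|&\le C\eta\,\E|G(B')-G(B)|+C\eta^2+C/M.\label{eq:J}
\end{align}
\end{prop}
\begin{proof}
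Write $p=p_B$, and consider on $B$ the matrix field
\[
H:=D^p\pi+\sigma\eta\,\partial_z\pi\otimes e_l .
\]
On each cell, $H$ is the derivative of $\pi$ along the leaves of that cell.

\emph{Step 1: from children to cells.} Let $B'$ be the child in the cell $Z$ with base $q$. Any two leaves of $Z$ differ by a vertical translation of length at most $s$. By Lemma~\ref{lem:stokes}, the averages of $H$ over two such leaves differ by $O(s/a)=O(1/M)$, and the same holds for $\det H$. Replacing $q$ by $q^-$ changes these averages by $O(s/a)$ as well. Hence
\begin{equation}\label{eq:cell}
G(B')=\avg_ZH+O(1/M),\qquad J(B')=\avg_Z\det H+O(1/M).
\end{equation}
Averaging over the children and using (G1), we get
\begin{equation}\label{eq:mean}
\E G(B')=\avg_BH+O(1/M),\qquad \E J(B')=\avg_B\det H+O(1/M).
\end{equation}

\emph{Step 2: the sign does not correlate with vertical derivatives.} Let $\psi$ be any smooth $1$-Lipschitz map. Since $\sigma$ does not depend on $z$,
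\[
\avg_B(\sigma\,\partial_z\psi)=\frac1{2\delta}\avg_Q\Big[\sigma(x_i)\big(\psi(x,g(x)+\delta)-\psi(x,g(x)-\delta)\big)\Big].
\]
The difference in the bracket is $4$-Lipschitz in $x$. Pairing each strip with an adjacent strip of opposite sign therefore gives
\begin{equation}\label{eq:sign}
|\avg_B(\sigma\,\partial_z\psi)|\le Cr/\delta\le C/M .
\end{equation}
Together with \eqref{eq:mean}, the case $\psi=\pi$ proves \eqref{eq:G}.

\emph{Step 3: mollification.} Let $\phi_\lambda$ be a standard mollifier on $\R^{k+1}$ supported in the ball of radius $\lambda$, and set $\bar\pi:=\pi*\phi_\lambda$. Then $\bar\pi$ is $1$-Lipschitz and $\|\bar\pi-\pi\|\le\lambda$. Define $\bar H$ like $H$, with $\bar\pi$ in place of $\pi$. Lemma~\ref{lem:stokes}, applied on each leaf of $B$, yields
\begin{equation}\label{eq:moll1}
J(B)=\avg_B\det D^p\bar\pi+O(1/M).
\end{equation}
To compare $H$ with $\bar H$, cut $Q$ into cubes $R$ of side $r$. On each of them $\sigma$ is constant. The part of $B$ above $R$ differs from the slanted prism
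\[
\{(x,z)\colon x\in R,\ |z-g(x)-\sigma(R)\eta(x_l-c_l(R))|\le\delta\}
\]
by a fraction $O(r/\delta)=O(1/M)$ of its volume. On this prism, the expressions defining $H$ and $\bar H$ are the derivatives of $\pi$ and $\bar\pi$ along the leaves. By Lemma~\ref{lem:stokes}, the averages of their determinants differ by $O(\lambda/r)=O(1/M)$. In view of \eqref{eq:mean},
\begin{equation}\label{eq:moll2}
\E J(B')=\avg_B\det\bar H+O(1/M).
\end{equation}

\emph{Step 4: expansion of the determinant.} The matrices $\bar H$ and $D^p\bar\pi$ differ only in their $l$-th column. Thus
\[
\det\bar H-\det D^p\bar\pi=\sigma\eta\,\big\langle(\cof D^p\bar\pi)e_l,\partial_z\bar\pi\big\rangle .
\]
Replace $\cof D^p\bar\pi$ by the constant matrix $\cof G(B)$. The resulting term has average $O(1/M)$, by \eqref{eq:sign} with $\psi=\bar\pi$. As $\cof$ is Lipschitz on bounded sets, \eqref{eq:moll1} and \eqref{eq:moll2} give
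\begin{equation}\label{eq:almost}
|\E J(B')-J(B)|\le C\eta\,\avg_B|D^p\bar\pi-G(B)|+C/M .
\end{equation}

\emph{Step 5: the mollified derivative is controlled by the children.} Define $\Gamma:=\avg_ZD^p\pi-G(B)$ on each cell $Z$, and $\Gamma:=0$ outside the cells. Since $|H-D^p\pi|\le\eta$, \eqref{eq:cell} implies
\begin{equation}\label{eq:Gamma}
\frac1{|B|}\int|\Gamma|\le\E|G(B')-G(B)|+\eta+C/M .
\end{equation}
Let $B^\circ$ be the set of points $y\in B$ such that the ball of radius $\lambda$ about $y$ is covered by cells. By (G1) and \eqref{eq:scales}, $|B\setminus B^\circ|\le C|B|/M$.

The function $W:=D^p\pi-G(B)-\Gamma$ is bounded by $C$ and has mean zero on every cell. For $y\in B^\circ$ and each cell $Z$ we thus have
\[
\Big|\int_Z\phi_\lambda(y-y')W(y')\,dy'\Big|\le C|Z|\,a\,\|\nabla\phi_\lambda\|\le C|Z|\,a\,\lambda^{-k-2}.
\]
The cells which meet the ball of radius $\lambda$ about $y$ have total volume at most $C\lambda^{k+1}$. Consequently $|W*\phi_\lambda|\le Ca/\lambda=C/M$ on $B^\circ$, and so
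\[
|D^p\bar\pi-G(B)|\le|\Gamma|*\phi_\lambda+C/M\qquad\text{on }B^\circ .
\]
Integrating and using \eqref{eq:Gamma}, we obtain
\[
\avg_B|D^p\bar\pi-G(B)|\le\E|G(B')-G(B)|+\eta+C/M .
\]
Inserting this into \eqref{eq:almost} proves \eqref{eq:J}.
\end{proof}

\subsection{Summing the Local Estimates}

\begin{prop}\label{prop:cauchy}
The currents $T_j$ satisfy \eqref{eq:cauchy}.
\end{prop}
\begin{proof}
Let $(f,\pi)\in\cJ$ with $\pi$ smooth. Put $G_j:=G(B_j)$, $J_j:=J(B_j)$ and $\Delta_j:=G_{j+1}-G_j$. On $A_j^c$ we have $\Delta_j=0$. Hence \eqref{eq:G} gives $|\E[\Delta_j\mid B_j]|\le C/M_j$, and
\[
\E|\Delta_j|^2=\E|G_{j+1}|^2-\E|G_j|^2-2\,\E\langle G_j,\Delta_j\rangle\le\E|G_{j+1}|^2-\E|G_j|^2+C/M_j .
\]
Since $|G_j|\le C$, summation yields
\begin{equation}\label{eq:energy}
\sum_j\E|\Delta_j|^2\le C .
\end{equation}

Let $f_j$ be the value of $f$ at the center of $B_j$. On $A_j$, the slab $B_j$ contains $B_{j+1}$ and has diameter $O(\ell_j)=O(1/M_j)$. Therefore
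\begin{align*}
T_j(f,\pi)&=\E[\mathbf 1_{A_j}f_jJ_j]+O(1/M_j),\\
T_{j+1}(f,\pi)&=\E[\mathbf 1_{A_j}f_jJ_{j+1}]+O(1/M_j)+O(\PP(A_j\setminus A_{j+1})).
\end{align*}
Conditioning on $B_j$ and applying \eqref{eq:J}, we find
\[
|T_{j+1}(f,\pi)-T_j(f,\pi)|\le C\big(\eta_j\,\E|\Delta_j|+\eta_j^2+1/M_j+\PP(A_j\setminus A_{j+1})\big).
\]
By the Cauchy--Schwarz inequality and \eqref{eq:energy}, the sum over $j\ge N$ is at most
\[
C\Big(\sum_{j\ge N}\eta_j^2\Big)^{1/2}+C\,2^{-N}+C\,\PP(A_N\setminus A).
\]
This bound does not depend on $(f,\pi)$ and tends to $0$.
\end{proof}

\section{Closed Forms under the Local Models}\label{sec:forms}

Let $U_j$ be the union of the sets $B^{(1)}$, where $B$ runs through the admissible slabs of generation $j$. These are open neighborhoods of $K$, and $U_{j+1}\subseteq K_j\subseteq U_j$ by (G2).

For each such $B$ choose smooth functions $\chi_B$ and $\hat\chi_B$ with values in $[0,1]$ and gradients bounded by $C/\delta_j$, such that
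\[
\chi_B=1\text{ on }B,\quad\spt\chi_B\subseteq B^{(1)},\qquad\hat\chi_B=1\text{ on }B^{(1)},\quad\spt\hat\chi_B\subseteq B^{(2)} .
\]
Writing $g_B$ for the affine function of $B$, set
\[
v_j(x,z):=\sum_B\hat\chi_B(x,z)\,(z-g_B(x)).
\]
The summands have disjoint supports, so
\begin{equation}\label{eq:v}
\|v_j\|\le3\delta_j,\qquad\|dv_j\|\le C,\qquad dv_j=dz-dg_B\ \text{ on }B^{(1)} .
\end{equation}

\begin{lem}\label{lem:localform}
For each $j$ there is a smooth function $u_j$ with $\|u_j\|\le r_j$ and $\|du_j\|\le C$ such that $\alpha_j:=u_j\,d(v_j-v_{j+1})$ satisfies
\[
\spt\alpha_j\subseteq U_j,\qquad\|\alpha_j\|\le Cr_j,\qquad\|d\alpha_j\|\le C,
\]
and $d\alpha_j=\eta_j\,dx_{i_j}\wedge dx_{l_j}$ on $U_{j+1}$.
\end{lem}
\begin{proof}
Let $B$ be admissible of generation $j$, and drop the index $j$ from the parameters. Extend the sign function $\sigma$ of $B$ periodically, and take a primitive which is bounded by $r$. Mollifying it at scale $s/2$ gives a smooth function $u_B$ of $x_i$ with $|u_B|\le r$ and $|u_B'|\le1$. If $B'=B_{q,m}$ is a child, then the base of $(B')^{(1)}$ lies in $q$ at distance more than $s/2$ from $\partial q$. Hence $du_B=\sigma(q)\,dx_i$ on $(B')^{(1)}$.

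Set $u_j:=\sum_B\chi_Bu_B$. As $r\le\delta$, we have $\|du_j\|\le C$. The bounds on $\alpha_j$ and on $d\alpha_j=du_j\wedge d(v_j-v_{j+1})$ follow from \eqref{eq:v}. Finally, let $B'=B_{q,m}$ be an admissible child of $B$. On $(B')^{(1)}\subseteq B$ we have $du_j=\sigma(q)\,dx_i$ and
\[
d(v_j-v_{j+1})=d(g_{B'}-g_B)=\sigma(q)\,\eta\,dx_l .
\]
The two signs cancel in the wedge product.
\end{proof}

\begin{prop}\label{prop:forms}
For all $1\le i<l\le k$ there are smooth $1$-forms $\beta_N$ with $\|\beta_N\|\to0$ and $\|d\beta_N\|\le C$ such that $d\beta_N=dx_i\wedge dx_l$ on a neighborhood of $K$.
\end{prop}
\begin{proof}
Choose a finite set $I_N$ of indices $j\ge N$ with $(i_j,l_j)=(i,l)$ such that $S_N:=\sum_{j\in I_N}\eta_j\ge1$. By Lemma~\ref{lem:localform}, the family $(\alpha_j)_{j\in I_N}$ is $(dx_i\wedge dx_l)$-coherent with residues $\eta_j$. Let $\beta_N$ be its aggregator divided by $S_N$. Then $\|\beta_N\|\le C\sum_{j\ge N}r_j\to0$, and Lemma~\ref{lem:aggr} gives the other two properties.
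\end{proof}

\begin{cor}\label{cor:noflat}
If $m\ge2$, then every flat $m$-chain $F$ in $\R^{k+1}$ with $\spt F\subseteq K$ is zero.
\end{cor}
\begin{proof}
Let $\gamma$ be a smooth compactly supported $(m-2)$-form. Forms which agree near $K$ have the same value under $F$. By Proposition~\ref{prop:forms} and Lemma~\ref{lem:flat},
\begin{equation}\label{eq:horizontal}
F(dx_i\wedge dx_l\wedge\gamma)=\lim_NF(d\beta_N\wedge\gamma)=0
\end{equation}
for $i<l$, and hence for all $i,l$.

By \eqref{eq:v}, on $U_j$ the form $dz-dv_j$ is a combination of $dx_1,\dots,dx_k$. Its coefficients are the components of the smooth map $\sum_B\hat\chi_Bp_B$, and they can be absorbed into $\gamma$. Thus \eqref{eq:horizontal} yields
\[
F(dz\wedge dx_i\wedge\gamma)=F(dv_j\wedge dx_i\wedge\gamma)
\]
for every $j$. The right-hand side tends to $0$ by \eqref{eq:v} and Lemma~\ref{lem:flat}. Every test form of degree $m$ is a sum of forms of the two types just considered, so $F=0$.
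\end{proof}

\section{The Flat Chain Conjecture}\label{sec:main}

A \emph{gauge} is a non-decreasing function $h\colon(0,\infty)\to(0,\infty)$, and $\cH^h$ denotes the associated Hausdorff measure.

\begin{thm}\label{thm:main}
Let $k\ge2$, and let $h$ be a gauge with $h(t)/t^k\to0$ as $t\downarrow0$. There are a compact, totally disconnected set $K\subseteq\R^{k+1}$ and a metric $k$-current $T$ supported in $K$ with the following properties.
\begin{enumerate}[nosep]
\item $T(1,x_1,\dots,x_k)\ge1/2$.
\item $K$ supports no non-zero flat $m$-chain for any $m\ge2$.
\item $\cH^h(K)=0$.
\end{enumerate}
In particular, $\tilde T$ is not a flat chain.
\end{thm}
\begin{proof}
Take $K$ from Section~\ref{sec:models}. By Proposition~\ref{prop:cauchy} and Lemma~\ref{lem:lift}, $T:=\lim_jT_j$ is a metric current with control measure $C\mu$. So it is supported in $K$. Property 1 follows from \eqref{eq:survive} and \eqref{eq:nonzero}, and property 2 is Corollary~\ref{cor:noflat}. Since $\tilde T\ne0$ and $\spt\tilde T\subseteq K$, the current $\tilde T$ is not a flat chain.

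It remains to arrange property 3. For $j\ge1$, the number $n_j$ of admissible slabs of generation $j$ is fixed before $\delta_j$ is chosen, and $\delta_j$ may be taken as small as we like. Choose it so that $n_j\delta_j^{-k}h(\delta_j)\le1/j$. Each admissible slab of generation $j$ is covered by $C\delta_j^{-k}$ sets of diameter at most $\delta_j$. Hence $\cH^h(K)=0$.
\end{proof}

\begin{cor}\label{cor:main}
Let $1\le k\le n$. The flat chain conjecture holds for metric $k$-currents in $\R^n$ if and only if $k=1$ or $k=n$.
\end{cor}
\begin{proof}
The two positive cases are proved in \cite{S} and \cite{DR}. For $2\le k\le n-1$, push $T$ forward by the inclusion $\R^{k+1}\subseteq\R^n$. If the associated classical current were a flat chain, then so would be its image $\tilde T$ under the orthogonal projection onto $\R^{k+1}$, see \cite[4.1.14]{F}.
\end{proof}

\section{Applications}\label{sec:appl}

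Throughout this section, $K$, $T$ and $\mu$ are as in the proof of Theorem~\ref{thm:main}.

\subsection{Unrectifiability and the Size of the Support}

The set $K$ is purely $m$-unrectifiable for every $m\ge2$. Otherwise, a compact piece of $K$ of positive $\cH^m$-measure would lie in an oriented $C^1$ submanifold of dimension $m$. This piece would define a non-zero rectifiable current, hence a flat chain, supported in $K$. Thus metric currents of arbitrarily high dimension can live on purely $2$-unrectifiable subsets of Euclidean space. The next result shows that the condition on the gauge in Theorem~\ref{thm:main} cannot be relaxed to allow $h(t)=t^k$.

\begin{prop}
Let $L\subseteq\R^n$ be a compact set of $\sigma$-finite $\cH^k$-measure which supports no non-zero flat $k$-chain. Then $\tilde S=0$ for every metric $k$-current $S$ supported in $L$.
\end{prop}
\begin{proof}
As above, $L$ is purely $k$-unrectifiable. By the Besicovitch--Federer theorem \cite[3.3.13]{F}, $P(L)$ is Lebesgue null for almost every orthogonal projection $P\colon\R^n\to\R^k$. For bounded Lipschitz $f$, the functional $(\varphi,\pi)\mapsto S(f\cdot(\varphi\circ P),\pi\circ P)$ is a metric $k$-current in $\R^k$ supported in $P(L)$. By \cite{DR}, the mass of such a current is absolutely continuous, so the current vanishes. Hence $S(f,P)=0$ for almost every $P$. By continuity this holds for all $P$, including the coordinate projections.
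\end{proof}

\subsection{Jacobians Are Not Stable under Aggregation}

For $\varepsilon>0$ let $\cJ_\varepsilon$ be the set of forms $f\,d\pi_1\wedge\dots\wedge d\pi_k$ with $(f,\pi)\in\cJ$ smooth and $\|\pi_1\|\le\varepsilon$. Let $\cJ_\varepsilon^{\circ\circ}$ be its bipolar in $L^1(\mu)$, that is, its closed absolutely convex hull.

Consider the pair $(i,l)=(1,2)$ in Proposition~\ref{prop:forms}. For large $N$, each of the forms $d\alpha_j\wedge dx_3\wedge\dots\wedge dx_k$, $j\in I_N$, belongs to $C\cJ_\varepsilon$. Their aggregate $d\beta_N\wedge dx_3\wedge\dots\wedge dx_k$ is bounded by $C$ and equals $dx_1\wedge\dots\wedge dx_k$ near $K$. It nevertheless leaves every fixed multiple of the bipolar.

\begin{cor}
There is $c>0$ such that, for every $\Lambda>0$ and all sufficiently small $\varepsilon>0$, the distance in $L^1(\mu)$ from $dx_1\wedge\dots\wedge dx_k$ to $\Lambda\cJ_\varepsilon^{\circ\circ}$ is at least $c$.
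\end{cor}
\begin{proof}
The current $\tilde T$ extends to a functional of norm at most $C$ on $L^1(\mu)$. For smooth $(f,\pi)$ we have $\tilde T(f\,d\pi_1\wedge\dots\wedge d\pi_k)=T(f,\pi)$, since this holds for each $T_j$.

We claim that $\kappa(\varepsilon):=\sup_{\cJ_\varepsilon}|\tilde T|$ tends to $0$ with $\varepsilon$. Let $(f^\nu,\pi^\nu)\in\cJ$ with $\|\pi_1^\nu\|\to0$. Subtracting constants from $\pi_2^\nu,\dots,\pi_k^\nu$ and passing to a subsequence, we may assume that $f^\nu\to f$ and $\pi^\nu\to\pi$ locally uniformly, where $\pi_1=0$. The mass bound and continuity then give $T(f^\nu,\pi^\nu)\to T(f,\pi)=0$, which proves the claim.

Now $|\tilde T|\le\Lambda\kappa(\varepsilon)$ on $\Lambda\cJ_\varepsilon^{\circ\circ}$, whereas $\tilde T(dx_1\wedge\dots\wedge dx_k)\ge1/2$.
\end{proof}

By Corollary~\ref{cor:main}, the Lusin type theorem for forms proposed in \cite{DM} is also false in general, because it implies the flat chain conjecture.

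\subsection{Flatness Cannot Be Tested in Dimension One}

For fixed smooth functions $\pi_2,\dots,\pi_k$ with bounded gradients, the functional $(f,\pi_1)\mapsto T(f,\pi_1,\dots,\pi_k)$ is a metric $1$-current. By \cite{S} it defines a flat chain. So all these one-dimensional contractions of $\tilde T$ are flat, although $\tilde T$ is not.

We do not know whether, for a classical current of finite mass and compact support, flatness of all such contractions implies that it comes from a metric current. A positive answer would describe the metric currents of $\R^n$ in terms of the decomposability bundle of \cite{AM}.

\end{document}
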